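\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\HM}{H_{\mathcal M}}
\newcommand{\DB}{\underline{\Omega}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
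\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Griff}{Griff}

\title{Chain Integrals at Large Complex Structure Limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study integrals of the holomorphic form of a degenerating Calabi-Yau threefold over chains bounded by algebraic curves. We prove that at every large complex structure limit, the regulator of every element of $K_3(\Qb)$ is the limit of such an integral, normalized by the fundamental period. In particular, the volume of every hyperbolic three-manifold occurs at every such point. For the mirror quintic there are no other limits, and the Griffiths group surjects onto $K_3(\Qb)\otimes\Q$. These results follow from an invariant cycle theorem for algebraic cycles. Let $Y$ be the special fibre of a minimal degeneration, and assume that its double locus is connected. Then every class in $K_0(Y)$ or $\HM^4(Y,\Q(2))$ that is algebraic over the field of moduli of $Y$ extends to the family, after an \'etale base change.
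\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

By a Calabi-Yau (CY) threefold we mean a smooth connected projective complex threefold with trivial canonical bundle and $H^1(\cO)=0$. Let $(S,0)$ be a pointed smooth algebraic curve with local parameter $t$; we shrink $S$ around $0$ whenever necessary. Let $X\to S-\{0\}$ be a smooth projective family of CY threefolds $X_t$, with holomorphic $3$-forms $\Omega_t$. After a finite base change the monodromy on $H_3(X_t,\Q)$ is unipotent, with logarithm $N$. The point $0$ is a \emph{large complex structure limit} if $N^3\neq0$. In that case the image of $N^3$ is spanned by a single cycle $\gamma_t$, and $\int_{\gamma_t}\Omega_t$ is the fundamental period.

Let $Z$ be an algebraic cycle of codimension two on $X$, with rational coefficients, whose fibres $Z_t$ bound rational $3$-chains $\Gamma_t$. Its \emph{normalized chain integral} is
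\begin{equation}\label{w}
w(t)=(2\pi i)^2\int_{\Gamma_t}\Omega_t\Big/\int_{\gamma_t}\Omega_t .
\end{equation}
We allow cycles that exist only after a finite base change. We shall compare the limits of these functions with the regulator
\[
\reg: K_3(\Qb)_\Q=\HM^1(\Qb,\Q(2))\longrightarrow \C/(2\pi i)^2\Q .
\]
Let $\cB\subset\C$ be the $\Q$-vector space of all numbers that represent a value of $\reg$. Its elements are the dilogarithms of elements of the Bloch group of $\Qb$. Their imaginary parts include the volumes of all complete hyperbolic $3$-manifolds of finite volume \cite{NY}.

Chain integrals arise in mirror symmetry with two kinds of boundary. For CY hypersurfaces in a toric variety, Huang, Lian, Yau and Zhu \cite{HLYZ} showed that chains bounded by the toric divisors give exactly the solutions of the GKZ system. Near the large complex structure limit these solutions are explicit Gamma series \cite{HLY}, so their leading constants are known. (The hyperplane conjecture concerns which of them are periods; see \cite{Lee}.) The other kind of boundary, mentioned in \cite{HLYZ} as a motivation, is an algebraic curve in a CY threefold. The integrals \eqref{w} are then the superpotentials of D-branes, and they satisfy inhomogeneous Picard-Fuchs equations \cite{MW,LLY}. No general formula describes them, because one does not know the curves.

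What is known in general is a constraint. Green, Griffiths and Kerr \cite{GGK} showed that the limit of a normal function is computed by the restriction of the cycle to the motivic cohomology of the singular fibre. Under this restriction a cycle may turn into a class in $K_1$ of a surface, $K_2$ of a curve, or $K_3$ of a point. This is the ``$K$-theory elevator'' of \cite{dA}; see also \cite{Sa}. Limits have been computed for particular lines and conics in particular families \cite{LW,JW}, and they agree with this picture. The theorems of Clemens \cite{Cl} and Voisin \cite{Vo} give infinitely many independent cycles on a very general member of a CY family, but they do not prescribe any invariant of these cycles. As far as we know, the question of which classes on the singular fibre actually arise has remained open, even for the mirror quintic.

We prove that they all do. Let $Y$ be the special fibre of a minimal model of the family, and suppose that its double locus is connected. Theorem \ref{invariant} says that every class in $\HM^4(Y,\Q(2))$ that is algebraic over the field of moduli of $Y$ extends to the family. Theorem \ref{main} deduces that \emph{at any large complex structure limit of any family of CY threefolds, every number in $\cB$ is the limit of a normalized chain integral}. For the mirror quintic, the set of limits is exactly $\cB$ (Corollary \ref{quintic}).

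The method is to attach complete intersection curves to a given curve on $Y$ until the union has no infinitesimal deformations. By Serre duality it then has no obstructions, so it deforms with $Y$. Removing obstructions by attaching curves is a familiar device on rationally connected varieties \cite{GHS,KT}, where it rests on the positivity of normal bundles. In the CY case there is no positivity, and we use arithmetic instead. Von Staudt's constructions show that a point with algebraic coordinates belongs to a rigid configuration of points and lines. This idea has been used in other settings by Paranjape \cite{Pa} and Vakil \cite{Va}. We apply it in the projective space of hyperplane sections of $Y$.

The paper is organized as follows. In \S\ref{limits} we reduce the problem of limits to an extension problem for cycles. In \S\ref{rigid} we construct rigid configurations of complete intersection curves on a singular CY threefold, and in \S\ref{extension} we use them to solve the extension problem. In \S\ref{lcsl} we verify that minimal degenerations satisfy the required hypotheses and prove the main theorems. In \S\ref{concluding} we discuss other degenerations and the limits of the method.

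\section{Limits of chain integrals}\label{limits}

For a possibly singular variety $V$, we write $\HM^i(V,\Q(j))$ for the motivic cohomology that satisfies cdh descent. It can be computed on a hyperresolution. There is a Chern character $\ch_2:K_0(V)\to\HM^4(V,\Q(2))$, compatible with pullback, and $\HM^4(V,\Q(2))=\CH^2(V)_\Q$ if $V$ is smooth.

Let $V$ be projective over an algebraically closed subfield of $\C$. Then
\[
\HM^3(V,\Q(0))=H^3_{\rm cdh}(V,\Q)=W_0H^3(V,\Q),
\]
because both sides are computed from the connected components of a hyperresolution. So $\alpha\in W_0H^3(V,\Q)$ and $\xi\in K_3(\Qb)_\Q$ have a product
\[
\alpha\cup\xi\in\HM^4(V,\Q(2)).
\]
Its class in $H^4(V,\Q)$ is zero. Since the regulator is multiplicative, we can fix signs so that its Abel-Jacobi invariant is
\begin{equation}\label{product}
\AJ(\alpha\cup\xi)=\reg(\xi)\,\alpha\ \in\ H^3(V,\C)\big/\big(F^2+H^3(V,\Q(2))\big).
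\end{equation}

We shall use the limit theorem of \cite[\S III.B]{GGK} in the following form; see also \cite[Thm.~5.2, Cor.~5.3]{dA}.

\smallskip
\emph{Let $\cX\to S$ be a projective semistable degeneration of threefolds. Let $z\in\CH^2(\cX)_\Q$, and assume that its restriction $z_0\in\HM^4(X_0,\Q(2))$ has class zero in $H^4(X_0,\Q)$. Let $a\in H^3(X_0,\C)$ represent $\AJ(z_0)$. Then the normal function of $z$ has a single-valued lift near $0$, which extends holomorphically to the canonical extension of $H^3/F^2$. Its value at $0$ is the image of $a$ under the specialization map $H^3(X_0)\to H^3_{\lim}$.}
\smallskip

Any representative $a$ may be prescribed, since a rational class on $X_0$ gives an invariant rational class on $X_t$ that can be added to the lift.

\begin{prop}\label{limit}
Assume that $0$ is a large complex structure limit. Let $\cY\to S$ be a flat projective extension of $X$, with special fibre $Y$. Let $\alpha\in W_0H^3(Y,\Q)$ specialize to the Poincar\'e dual of $\gamma_t$, and let $\xi\in K_3(\Qb)_\Q$. Suppose that $\alpha\cup\xi$ is the restriction of a class $z\in\HM^4(\cY,\Q(2))$, and let $Z$ represent $z|_X\in\CH^2(X)_\Q$.

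Then for each $c\in\C$ representing $\reg(\xi)$, after a finite base change, there are chains $\Gamma_t$ with $\partial\Gamma_t=Z_t$ such that $w(t)$ is single-valued and holomorphic at $0$, with $w(0)=c$.
\end{prop}

\begin{proof}
After a base change there is a semistable model $\cX$ with a morphism to $\cY$ \cite{KKMS}. Pull back $z$ and $\alpha$ to it. By \eqref{product} we may apply the limit theorem with $a=c\alpha$. For $t\ne0$ the resulting lift is the functional $(2\pi i)^2\int_{\Gamma_t}$ on $F^2$, for a rational chain $\Gamma_t$ bounding $Z_t$.

Scale $\Omega_t$ so that it generates the canonical extension of $F^3$. Then $(2\pi i)^2\int_{\Gamma_t}\Omega_t$ and $\int_{\gamma_t}\Omega_t$ are holomorphic at $0$, with values $c\langle\alpha,\Omega_0\rangle$ and $\langle\alpha,\Omega_0\rangle$. The line $W_0H^3_{\lim}$ has type $(0,0)$, so it spans $H^3_{\lim}/F^1$, which is dual to $F^3$. Hence $\langle\alpha,\Omega_0\rangle\neq0$.
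\end{proof}

\begin{ques}\label{question}
Which classes in $\HM^4(Y,\Q(2))$ extend to $\cY$?
\end{ques}

The next two sections answer this for a class of singular CY threefolds $Y$. The argument takes place on $Y$ alone, and applies to all its deformations at once.

\section{Rigid configurations of curves}\label{rigid}

Let $k\subset\C$ be an algebraically closed field of finite transcendence degree over $\Q$. In this section and the next, $Y$ is a connected reduced projective threefold over $k$ with the following properties.
\begin{enumerate}
\item[(Y1)] $Y$ is Gorenstein, $\omega_Y\simeq\cO_Y$, and $H^1(Y,\cO_Y)=0$.
\item[(Y2)] There is an open set $Y^\circ$, with complement of dimension at most one, on which every singularity is \'etale locally $\{xy=0\}\times\mathbb A^2$.
\item[(Y3)] The sheaf of rings $\cO_Y$ has no nonzero global derivation.
\end{enumerate}
Derivations in (Y3) are not required to be $k$-linear. For $k=\Qb$ they are automatically so, and (Y3) says that $H^0(Y,T_Y)=0$. Let $D$ be the singular locus of $Y^\circ$, a smooth surface, and put $Y^{sm}=Y^\circ-D$.

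Call a closed curve $C\subset Y$ \emph{admissible} if it lies in $Y^\circ$, is smooth away from $D$, and near each point of $C\cap D$ is cut out by two functions that restrict to local coordinates on $D$. Such a curve has nodes exactly along $C\cap D$. Its normal sheaf $N_C$ is a bundle of rank two.

A \emph{contact} between admissible curves $C$ and $C'$ is a point $p\in C\cap C'\cap Y^{sm}$ at which their tangent lines are distinct. It defines a linear form, up to scale, on $H^0(N_C)\oplus H^0(N_{C'})$:
\begin{equation}\label{contact}
(s,s')\longmapsto s(p)-s'(p)\in T_pY/(T_pC+T_pC').
\end{equation}
The form vanishes exactly when $s(p)$ and $s'(p)$ are the images of one vector in $T_pY$. A \emph{motion} of a finite set of admissible curves $C_i$ is an element of $\bigoplus H^0(N_{C_i})$ killed by all contact forms. Our aim is to find large sets of curves without nonzero motions.

\subsection{Pencils}
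By (Y1), Serre vanishing and duality, we can fix a very ample line bundle $H$ such that $H^i(Y,H^j)=0$ for $i=1,2$ and all $j\in\mathbb Z$, and such that $W=H^0(Y,H)$ has dimension at least $6$. Let $\PP(W)$ be the space of hyperplane sections. We identify its lines and planes with subspaces of $W$, and its points with vectors spanning them. For $p\in Y^{sm}$, let $W_p$ be the space of sections vanishing at $p$. Each $a\in W_p$ has a differential $d_pa:T_pY\to H|_p$.

A line $\ell\subset\PP(W)$ is \emph{good} if its base locus $R_\ell$ lies in $Y^\circ$ and two generators of $\ell$ vanish transversally on $Y^{sm}$ and on $D$. Then $R_\ell$ is admissible. A plane is \emph{good} if its base locus is a reduced finite subset of $Y^{sm}$. A point is \emph{good} if it lies on a good line.

Goodness of lines and planes is an open condition. By Bertini's theorem a general line is good, a general line in $\PP(W_p)$ is good for each $p\in Y^{sm}$, and a general plane through a good line is good. The Koszul complex and the vanishing above give
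\[
H^0(N_{R_\ell})=\Hom(\ell,H^0(R_\ell,H))=\Hom(\ell,W/\ell)
\]
for a good line $\ell$. Here a normal vector $v$ at $p\in Y^{sm}$ corresponds to $a\mapsto d_pa(v)$. They also show that an element of $W$ vanishing on the base locus of a good plane belongs to that plane.

Let $P$ be a finite set of good points, and let $\cL(P)$ be the set of good lines containing at least two points of $P$. Let $M(P)$ be the space of first order deformations of $P$ that preserve collinearity along good lines. Thus an element of $M(P)$ is a tuple of velocities $\dot a\in W/ka$, for $a\in P$, with the following property: for each good line $\ell$ there is a linear map $\ell\to W/\ell$ sending every $a\in P\cap\ell$ to $\dot a$ mod $\ell$.

\begin{lem}\label{anchors}
There is a finite set $A$ of good points with the following property. If $P\supset A$ and $(s_\ell)$ is a motion of the curves $R_\ell$, $\ell\in\cL(P)$, then there is $(\dot a)\in M(P)$ such that $s_\ell(a)\equiv\dot a$ mod $\ell$ for all $\ell\in\cL(P)$ and $a\in P\cap\ell$.
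\end{lem}

\begin{proof}
Consider a point $a$ and good lines $\ell_1,\dots,\ell_j$ through it, with $1\le j\le4$. Call $d\in\PP(W)$ \emph{suitable} for these data if $d\notin\sum\ell_i$, the line $\langle a,d\rangle$ is good, and all the planes $\langle\ell_i,d\rangle$ are good. For given data a general $d$ is suitable. For given $d$, suitability is an open condition on each stratum of data where $j$ and $\dim\sum\ell_i$ are constant. By quasi-compactness, some finite set $A$ of good points contains a suitable point for all data.

Fix $a\in P$. For $\ell\in\cL(P)$ through $a$, regard the coset $s_\ell(a)$ as an affine line $\Lambda_\ell\subset W/ka$ with direction $\ell/ka$. Suppose that two such lines $\ell,\ell'$ span a good plane. Every base point $p$ of this plane is a contact of $R_\ell$ and $R_{\ell'}$, so $s_\ell(a)$ and $s_{\ell'}(a)$ have the same value at $p$. Hence they agree modulo $\ell+\ell'$, which means that $\Lambda_\ell$ meets $\Lambda_{\ell'}$.

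Since $a$ is good, we can use $A$ twice to find $m_1,m_2\in\cL(P)$ through $a$ that span a good plane. Define $\dot a$ to be the point $\Lambda_{m_1}\cap\Lambda_{m_2}$. Given $\ell\in\cL(P)$ through $a$, let $m_3$ join $a$ to a point of $A$ suitable for $(\ell,m_1,m_2)$. Let $m_4$ join $a$ to one suitable for $(\ell,m_1,m_2,m_3)$. Three affine lines with independent directions that meet pairwise are concurrent. Applied to $(m_1,m_2,m_3)$ and $(m_1,m_2,m_4)$, this gives $\Lambda_{m_3}\cap\Lambda_{m_4}=\{\dot a\}$. Applied to $(\ell,m_3,m_4)$, it gives $\dot a\in\Lambda_\ell$.
\end{proof}

\subsection{Von Staudt constructions with good lines}
We can use only good lines, so the arithmetic encoded in our configurations has to avoid finitely many numbers.

\begin{lem}\label{numbers}
Let $B\subset k-\{0,1\}$ be finite, let $\tau_1,\dots,\tau_r\in k-B$ be a transcendence basis of $k$, and let $u\in k-B$. There is a finite set $T\subset k-B$, containing $0,1,u$ and the $\tau_j$, with the following property. Suppose that $\delta:T\to k$ vanishes on the $\tau_j$ and satisfies each of the rules
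\begin{equation}\label{leibniz}
\delta(x+y)=\delta(x)+\delta(y),\qquad \delta(xy)=x\delta(y)+y\delta(x)
\end{equation}
whenever its three arguments lie in $T$. Then $\delta=0$.
\end{lem}

\begin{proof}
The rules give $\delta(0)=\delta(1)=0$. Choose an integer $M\ge2$ larger than $|b|$ for all $b\in B$. Include in $T$ all integers in $[M,L]$, where $L\ge M^2+M$ will be chosen large. Then
\[
\delta(n+1)+\delta(M)=\delta(n+M+1)=\delta(n)+\delta(M+1)
\]
for $M\le n<L-M$, so $\delta$ is an affine function on $[M,L-M]$. It is linear there because $\delta(2M)=2\delta(M)$, and zero because $\delta(M^2)=2M\delta(M)$. By additivity it vanishes on $[M,L]$.

Take an integer polynomial $\Phi$ with $\Phi(\tau,u)=0$ and $\partial_u\Phi(\tau,u)\neq0$, of total degree $d$. Choose an integer $n\geq M$ so large that every monomial of degree between $1$ and $d$ in the complex numbers $\tau_j'=\tau_j+n$ and $u'=u+n$ has real part at least $M$. In these shifted variables write $\Phi=g-h$, where every monomial of degree at most $d$ occurs in both $g$ and $h$ with an integer coefficient at least $M$. Take $L$ larger than $n$ and all these coefficients.

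Include in $T$ the values at $(\tau',u')$ of the monomials, and of the terms and partial sums of $g$ and $h$. Apart from the monomial $1$, these have real part at least $M$, so none lies in $B$. If $q$ is any of these polynomials, the rules give
\[
\delta(q(\tau',u'))=\partial_{u}q(\tau',u')\,\delta(u).
\]
Since $g$ and $h$ have the same value and different derivatives, $\delta(u)=0$. Hence $\delta=0$.
\end{proof}

Let $\fg$ be the space of additive maps $\phi:W\to W$ such that $\phi(ca)=c\phi(a)+\delta(c)a$ for some derivation $\delta$ of $k$. It is a finite dimensional $k$-vector space. Each $\phi\in\fg$ induces an element $\dot a=\phi(a)$ of $M(P)$.

\begin{lem}\label{staudt}
Every finite set of good points is contained in a finite set $P$ of good points for which $\fg\to M(P)$ is surjective.
\end{lem}

\begin{proof}
Choose a basis $e_0,\dots,e_n$ of $W$ so general that every line joining two points with coordinates in $\{0,\pm1\}$ is good. For $i\ge2$, give the plane $\Pi_i=\langle e_0,e_1,e_i\rangle$ the affine coordinates $(x,y)\mapsto e_0+xe_1+ye_i$. Let $B$ be the set of $u\in k$ such that one of the lines
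\[
x=u,\qquad y=u,\qquad x+y=u,\qquad y=ux
\]
in some $\Pi_i$ is not good. It does not contain $0$ or $1$, so it is finite by openness. Choose a transcendence basis $\tau_j$ outside $B$, and put
\[
F=\{e_i\}_{i\geq0}\cup\{e_0+e_i\}_{i\ge1}\cup\{e_0+\tau_je_1\}_j.
\]

If $P\supset F$, any element of $M(P)$ can be made to vanish on $F$ by subtracting an element of $\fg$. Indeed, a linear map removes the velocities of the $e_i$. The point $e_0+e_i$ then moves along $\langle e_0,e_i\rangle$, and a diagonal matrix removes these velocities. The points $e_0+\tau_je_1$ then move along $\langle e_0,e_1\rangle$, and a derivation of $k$, applied to coordinates, removes theirs.

Call a point \emph{pinned} if it belongs to a finite set $P\supset F$ of good points such that every element of $M(P)$ vanishing on $F$ is zero. A finite union of such sets is again such a set. So it suffices to show that every good point is pinned. We use the following observation repeatedly: if two distinct good lines meet, and each contains two pinned points, then their intersection is pinned. For example, $e_1-e_i$ is pinned.

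We first show that $e_0+ue_i$ is pinned for $u\notin B$ and $i\geq1$. Take $T$ as in Lemma \ref{numbers}. Let $P$ consist of $F$, the points $e_1-e_i$, and the grids $T\times T\subset\Pi_i$. Consider an element of $M(P)$ that vanishes on $F$, hence also at the points $e_1-e_i$. For $x\in T$ the point $e_0+xe_1$ has velocity $\delta(x)e_1$ for some $\delta(x)\in k$, and $\delta(\tau_j)=0$. The antidiagonal lines show that $(0,y)$ has velocity $\delta(y)e_i$. The horizontal and vertical lines then show that $(x,y)$ has velocity $\delta(x)e_1+\delta(y)e_i$.

If $x+y\in T$, the points $(x,y)$, $(x+y,0)$ and $e_1-e_i$ lie on a good line, and this gives the first rule in \eqref{leibniz}. If $xy\in T$, the points $(0,0)$, $(1,y)$ and $(x,xy)$ lie on a good line, and this gives the second. Hence $\delta=0$, and all points of $P$ are pinned.

Next let $a=e_0+\sum a_ie_i$, and put $a_I=e_0+\sum_{i\in I}a_ie_i$ for $I\subset\{1,\dots,n\}$. Suppose that all $a_i\notin B$ and that the lines $\langle a_{I-\{i\}},e_i\rangle$, $i\in I$, are all good. These are open conditions, and they hold when all $a_i=1$. For $|I|\ge2$ the point $a_I$ is the intersection of two of these lines, so $a$ is pinned by induction on $|I|$. Thus the pinned points contain a dense open set. Finally, any good point lies on two distinct good lines that meet this open set.
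\end{proof}

\begin{prop}\label{nomotion}
Every finite set of good lines is contained in a finite set $\cL$ of good lines such that the curves $R_\ell$, $\ell\in\cL$, have no nonzero motion.
\end{prop}

\begin{proof}
Let $p\in Y^{sm}$ be a contact of $R_\ell$ and $R_{\ell'}$, for good lines $\ell,\ell'$. It imposes a linear condition on $\phi\in\fg$, namely that some $v\in T_pY$ satisfies
\begin{equation}\label{tangent}
\phi(a)(p)=d_pa(v)
\end{equation}
for all $a\in\ell+\ell'$. We claim that only scalars satisfy all these conditions.

Suppose that $\phi$ does, and fix $p$. The map $a\mapsto\phi(a)(p)$ is $k$-linear on $W_p$. On a general four dimensional subspace of $W_p$ it is a combination of the three components of $d_p$. It is therefore such a combination on $W_p$, and one vector $v$ satisfies \eqref{tangent} for all $a\in W_p$.

Extend $\phi$, with its derivation $\delta$ of $k$, to a derivation of the ring $\operatorname{Sym}W$. Let $G$ be a homogeneous polynomial vanishing on $Y$, and write $G=\sum a_jG_j$ with $a_j\in W_p$. Then
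\[
\phi(G)(p)=\sum\phi(a_j)(p)\,G_j(p)=d_pG(v)=0 .
\]
Since $Y$ is reduced and $Y^{sm}$ is dense, $\phi$ preserves the ideal of $Y$. It thus induces a derivation of $\cO_Y$, which is zero by (Y3). So $\delta=0$, and $\phi(a)b=a\phi(b)$ on $Y$ for all $a,b\in W$. The quotients $\phi(a)/a$ glue to a regular function on $Y$, which is constant. This proves the claim.

As $\fg$ is finite dimensional, finitely many triples $(p,\ell,\ell')$ already cut out the scalars. Apply Lemma \ref{staudt} to a set containing $A$, two points on each line in these triples, and two points on each of the given lines. Put $\cL=\cL(P)$. By Lemma \ref{anchors} and the choice of $P$, any motion has the form $s_\ell=\phi|_\ell$ mod $\ell$ with $\phi\in\fg$. The chosen contacts force $\phi$ to be a scalar, so the motion is zero.
\end{proof}

\section{Extension of cycles from a singular Calabi-Yau threefold}\label{extension}

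We keep the hypotheses (Y1)--(Y3). Let $K\supset k$ be algebraically closed, let $(S,0)$ be a pointed smooth curve over $K$, and let $\cY\to S$ be any flat projective family with special fibre $Y_K$. We say that a class on $Y$ \emph{extends} if its pullback to $Y_K$ is the restriction of a class on $\cY\times_SS'$, for some \'etale neighbourhood $(S',0)\to(S,0)$.

The classes in $K_0(Y)$ that extend form a subring. It contains all line bundles, because $H^2(Y,\cO_Y)=0$. It also contains $[\cO_p]$ for $p\in Y^{sm}$, because $\cY\to S$ is smooth at $p$ and has \'etale local sections through $p$.

Let $\Sigma$ be a projective nodal curve, possibly disconnected. Call a map $f:\Sigma\to Y^\circ$ \emph{admissible} if it is unramified and, near each point of $f^{-1}(D)$, is \'etale onto an admissible curve. Such a map is locally a regular immersion of codimension two. Its normal bundle $N_f$ has determinant $\omega_\Sigma$, since $\omega_Y$ is trivial. Hence $N_f\simeq N_f^\vee\otimes\omega_\Sigma$, and
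\begin{equation}\label{serre}
H^1(N_f)\simeq H^0(N_f)^\vee .
\end{equation}

\begin{lem}\label{lift}
If $f$ is admissible and $H^0(N_f)=0$, then $[f_*\cO_\Sigma]\in K_0(Y)$ extends.
\end{lem}

\begin{proof}
We may assume that $\Sigma$ is connected. The cotangent complex of $f$ is $N_f^\vee[1]$. So the obstructions to deforming $(\Sigma,f)$ along with $Y$ lie in $H^1(N_f)$ \cite[III.2.1]{Il}, which is zero by \eqref{serre}. The algebraic stack of stable maps to the fibres of $\cY\to S$ \cite{AO} is therefore smooth over $S$ at $f$. After an \'etale base change we obtain a flat family of curves $\widetilde\Sigma\to S$ and a finite map $\tilde f:\widetilde\Sigma\to\cY$ extending $f$. The sheaf $\tilde f_*\cO$ is flat over $S$, and its restriction $f_*\cO_\Sigma$ is perfect on $Y$. Hence it is perfect near $Y$ and gives the required class.
\end{proof}

The next lemma turns a configuration without motions into a map with $H^0(N_f)=0$. The point is that independence of the contact forms prevents the nodes from being smoothed.

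\begin{lem}\label{glue}
Let $f_v:\Sigma_v\to Y$ be finitely many admissible maps. Choose pairs of smooth points $(p_e,p_e')$ on $\bigsqcup\Sigma_v$, all distinct, such that the two points of each pair have the same image and distinct tangent lines in $Y$. Suppose that the corresponding forms $\lambda_e$, defined as in \eqref{contact}, are a basis of $\big(\bigoplus H^0(N_{f_v})\big)^\vee$. Let $f:\Sigma\to Y$ be obtained by identifying $p_e$ with $p_e'$ for every $e$. Then $f$ is admissible and $H^0(N_f)=0$.
\end{lem}

\begin{proof}
Admissibility is clear. Fix a generator $\Omega$ of $\omega_Y$. At the node $e$, choose formal coordinates $x,y,z$ on $Y$ in which $\Sigma$ is $\{xy=z=0\}$ and $\Omega=dx\wedge dy\wedge dz$ at the origin.

A section $s$ of $N_f$ sends the equations $xy$ and $z$ to functions $g$ and $h$ on $\Sigma$. On the $x$-axis and the $y$-axis it gives the normal fields
\[
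\frac gx\,\partial_y+h\,\partial_z,\qquad \frac gy\,\partial_x+h\,\partial_z .
\]
Put $u_e=g(0)$. Thus $s$ gives a section $s_v$ of each $N_{f_v}$, with at most simple poles at the new nodes.

Let $\sigma=(\sigma_v)\in\bigoplus H^0(N_{f_v})$. Then $\Omega(s_v,\sigma_v,\cdot)$ is a section of $\omega_{\Sigma_v}$ with at most simple poles at those points. Its residue on the $x$-axis is $u_e$ times the $\partial_z$-component of $\sigma$ on that branch. On the $y$-axis it is $-u_e$ times the corresponding component. The difference of the two components is $\lambda_e(\sigma)$. The residue theorem gives
\[
\sum_eu_e\lambda_e(\sigma)=0\qquad\text{for all }\sigma .
\]
The $\lambda_e$ are independent, so all $u_e$ vanish and the $s_v$ are regular. Their $\partial_z$-components at the node $e$ both equal $h(0)$, so $(s_v)$ is killed by every $\lambda_e$. The $\lambda_e$ span the dual space, so $s=0$.
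\end{proof}

In the configurations of \S\ref{rigid}, several contacts may occur at one point of a curve. We separate them by passing to covers that have no additional normal fields.

\begin{lem}\label{cover}
Let $R=R_\ell$ for a good line $\ell$. For every sufficiently large prime $m$ there is a cyclic \'etale cover $\pi:\widetilde R\to R$ of degree $m$ with $H^0(\pi^*N_R)=H^0(N_R)$.
\end{lem}

\begin{proof}
Put $\theta=H|_R$. Then $N_R\simeq\theta^{\oplus2}$ and $\theta^2\simeq\omega_R$. Let $J=\Pic^0(R)$, a semiabelian variety, and consider the closed subset $\Theta=\{L\in J: H^0(\theta\otimes L)\neq0\}$.

We check that $\Theta\ne J$, following \cite[\S2]{Be}. Since $\theta^2\simeq\omega_R$, every vertex of the dual graph has even valence. So we can orient the graph with equally many incoming and outgoing edges at each vertex. Let $R_v$ be a normalized component, and let $O_v$ be its divisor of outgoing branches. Then $\theta|_{R_v}(-O_v)$ has degree $g(R_v)-1$. Twist it by a bundle $L_v$ of degree zero so that it has no cohomology. Evaluation on the outgoing branches is now an isomorphism from $\bigoplus H^0(R_v,\theta\otimes L_v)$ to the sum of the fibres at the nodes. Hence so is the map
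\[
s\longmapsto\big(s(\mathrm{out}_e)-c_e\,s(\mathrm{in}_e)\big)_e
\]
for general nonzero constants $c_e$. These constants glue the $L_v$ to a bundle $L\notin\Theta$.

By the Manin-Mumford theorem for semiabelian varieties \cite{Hi,Mc}, the torsion points of $\Theta$ lie in finitely many torsion translates $\zeta_i+J_i$ of proper semiabelian subvarieties. Let $m$ be a prime larger than the number of translates and the orders of the $\zeta_i$. A point of $J[m]$ in $\zeta_i+J_i$ then lies in $J_i[m]$. These proper subspaces are too few to cover the $\mathbb F_m$-vector space $J[m]$. Choose $L\in J[m]$ outside all of them, so that $L^j\notin\Theta$ for $0<j<m$. The cover with $\pi_*\cO=\bigoplus_{j=0}^{m-1}L^j$ has the required property.
\end{proof}

\begin{thm}\label{K0}
Under (Y1)--(Y3), every class in $K_0(Y)$ extends.
\end{thm}

\begin{proof}
We first show that $[\cO_C]$ extends for every admissible curve $C$. A nonzero $s\in H^0(N_C)$ is nonzero at infinitely many points $p\in C\cap Y^{sm}$. For such a point and a general line $\ell\subset\PP(W_p)$, the point $p$ is a contact of $C$ and $R_\ell$ whose form does not kill $(s,0)$. So we can choose distinct points $p_j\in C$ and good lines $\ell_j$ such that the corresponding contact forms restrict to a basis of $H^0(N_C)^\vee$.

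Enlarge $\{\ell_j\}$ to a set $\cL$ as in Proposition \ref{nomotion}. The contact forms among the curves $R_\ell$, $\ell\in\cL$, span the dual of $\bigoplus H^0(N_{R_\ell})$. Choose a basis among them. Together with the forms at the $p_j$, it is a basis of the dual of
\[
H^0(N_C)\oplus\bigoplus_{\ell\in\cL}H^0(N_{R_\ell}).
\]
Replace each $R_\ell$ by a cover $\pi_\ell$ as in Lemma \ref{cover}, of degree greater than the number of chosen contacts. This does not change the space above or the forms, and the contacts can now be lifted to pairwise distinct points. Lemma \ref{glue} gives an admissible map $f$ with $H^0(N_f)=0$, and
\[
[f_*\cO_\Sigma]=[\cO_C]+\sum_\ell[\pi_{\ell*}\cO]-\sum_e[\cO_{f(p_e)}].
\]
The left side extends by Lemma \ref{lift}. Each $\pi_{\ell*}\cO$ is a sum of line bundles on $R_\ell$. Such a bundle is given by a divisor supported in $R_\ell\cap Y^{sm}$, so its class differs from $[\cO_{R_\ell}]=(1-[H^{-1}])^2$ by classes of points of $Y^{sm}$. Therefore $[\cO_C]$ extends.

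Now let $E$ be a vector bundle on $Y$. After twisting by a power of $H$ and adding a trivial bundle, we may assume that $E$ is globally generated of rank $r\ge2$. Apply Kleiman's transversality theorem to $Y^{sm}$, to $D$, and to a smooth stratification of $Y-Y^\circ$. It shows that $r-1$ general sections have rank at least $r-2$ everywhere, and that their degeneracy locus $C$ is an admissible curve or is empty. The exact sequence
\[
0\to\cO_Y^{r-1}\to E\to I_C\otimes\det E\to0
\]
gives $[E]=r-1+[\det E](1-[\cO_C])$. So $[E]$ extends.
\end{proof}

\begin{cor}\label{motivic}
If in addition $Y$ has Du Bois singularities, then every class in $\HM^4(Y,\Q(2))$ extends.
\end{cor}

\begin{proof}
It suffices to show that $\ch_2:K_0(Y)_\Q\to\HM^4(Y,\Q(2))$ is surjective. We use two results of Elmanto and Morrow \cite[Thm.~1.1(2) and \S1.2]{EM}, which refine earlier work of Corti\~nas, Haesemeyer, Schlichting and Weibel. The weight two part of $K_0(Y)_\Q$ is $H^4$ of their complex $\Q(2)^{\rm mot}(Y)$, and there is a fibre sequence
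\[
\Q(2)^{\rm mot}(Y)\to\Q(2)^{\rm cdh}(Y)\to
\operatorname{Cone}\big(R\Gamma(Y,L\Omega^{<2}_{/\Q})\to R\Gamma_{\rm cdh}(Y,\Omega^{<2}_{/\Q})\big)[-1].
\]
So we must show that $H^3$ of this cone vanishes.

The cdh cohomology of $\Omega^p_{/k}$ is that of the Du Bois complex $\DB^p_Y$ \cite{HJ}. Since $\cO_Y\simeq\DB^0_Y$, neither the functions nor the term $\Omega^1_{k/\Q}\otimes\cO_Y$ contributes to the cone. The group in question is thus $\mathbb H^2(Y,Q)$, where
\[
Q=\operatorname{Cone}(L_{Y/k}\to\DB^1_Y).
\]
The sheaves $\cH^q(Q)$ with $q<0$ are supported on the singular locus, of dimension at most two. On $Y^\circ$ the complex $\DB^1_Y$ is $\Omega^1_Y$ modulo torsion, so $\cH^0(Q)$ is supported in dimension at most one. It remains to show that $\cH^1(\DB^1_Y)$ has finite support and that $\cH^2(\DB^1_Y)=0$.

Let $V$ be Du Bois of dimension $n\ge2$. One has $\cH^q(\DB^p_V)=0$ for $p+q>n$ \cite{GNPP}. In the spectral sequence $E_1^{p,q}=\cH^q(\DB_V^p)^{an}\Rightarrow\C_V$, the term $E_1^{1,n-1}$ therefore has no outgoing differential. It has no incoming one because $E_1^{0,n-1}=0$. Hence $\cH^{n-1}(\DB^1_V)=0$. Taking $V=Y$ gives the second assertion. For the first, take $V$ to be a general hyperplane section of $Y$, which is Du Bois, and use the exact triangle $\cO_V(-1)\to\DB^1_Y\otimes\cO_V\to\DB^1_V$ of \cite{GNPP}.
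\end{proof}

\section{Chain integrals at large complex structure limits}\label{lcsl}

We return to a family $X\to S-\{0\}$ of complex CY threefolds. By semistable reduction and Fujino's theorem \cite[Thm.~1.1]{Fu}, after a finite base change it has a \emph{minimal model}. This is a projective extension $\cY\to S$ with reduced special fibre $Y=\bigcup Y_i$, such that $\cY$ is $\Q$-factorial and terminal, $(\cY,Y)$ is dlt, and $K_\cY\sim0$.

The fibre $Y$ is connected and Gorenstein, with trivial dualizing sheaf. It is Du Bois, and consequently $h^1(\cO_Y)=h^1(\cO_{X_t})=0$ \cite{KK}. Since $\cY$ is smooth in codimension two and the pair is dlt, $Y$ has normal crossings in codimension one. So (Y1) and (Y2) hold. It remains to arrange (Y3).

The \emph{strata} of $Y$ are the components of the intersections of the $Y_i$. They are normal, they are exactly the lc centres of $(\cY,Y)$, and the pair has simple normal crossings at their generic points. Taking residues of a generator of $\omega_Y$ gives a rational top form $\Omega_V$ on each stratum $V$. By adjunction, $\Omega_V$ has at most a simple pole along any divisor over $V$, and the centre of any such pole is a smaller stratum \cite[Thms.~4.16, 4.19]{Ko}. The \emph{double locus} of $Y$ is $\bigcup_{i\ne j}Y_i\cap Y_j$.

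\begin{lem}\label{fields}
If $Y$ is reducible and its double locus is connected, then $H^0(Y,T_Y)=0$.
\end{lem}

\begin{proof}
The group $\Aut^0(Y)$ has Lie algebra $H^0(T_Y)$. It is linear, since $H^1(\cO_Y)=0$ implies that it preserves an ample line bundle. It preserves each stratum $V$, and acts on $\Omega_V$ by a character. We must show that it contains neither $\G_a$ nor $\G_m$.

Suppose that $\G_a$ acts nontrivially on a component $V$. The function field of $V$ is then $F(x)$, where $F$ is the field of invariants and $\G_a$ translates $x$. The invariant form $\Omega_V$ is $dx\wedge\eta$, with $\eta$ a top form of $F$. It has a double pole at $x=\infty$, which is impossible.

Now suppose that $\G_m$ acts nontrivially on $Y$. Passing to a cover of $\G_m$, linearize an ample bundle. Let $\mu$ be its weight at a fixed point, with the sign chosen so that along a nonconstant orbit $\mu$ is larger at the limit at $\infty$ than at the limit at $0$.

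Let $V$ be a stratum on which the action is nontrivial. Its function field is $F(x)$, where $F$ is the field of invariants and $x$ has positive weight. So $\Omega_V=x^n\,d\log x\wedge\eta$, and $n=0$ because the poles are at most simple. Thus $\Omega_V$ has poles at both $x=0$ and $x=\infty$. Their centres $V_0$ and $V_\infty$ are smaller strata. They are swept out by the limits of general orbits, so they are pointwise fixed, and $\mu(V_0)<\mu(V_\infty)$.

Let $U$ be a pointwise fixed stratum in the double locus. At a general point of $U$ we have $Y=\{\prod_jx_j=0\}$, where $j$ runs over the components containing $U$. Let $w_j(U)$ be the weight on the tangent direction of $x_j$ normal to $U$. We claim that
\[
w=\sum_jw_j(U)
\]
does not depend on $U$.

Choose $m$ such that all $mY_j$ are Cartier on $\cY$. For $i\neq j$, the bundle $\cO(mY_j)|_{Y_i}$ has a unique linearization for which its tautological section is invariant. If $i'\ne i,j$, the linearizations on $Y_i$ and $Y_{i'}$ agree on $Y_i\cap Y_{i'}$, since that section is generically nonzero there. Each stratum of the double locus lies in some $Y_i$ with $i\ne j$. So $\cO(mY)=\bigotimes_j\cO(mY_j)$ is linearized on all these strata, compatibly with restriction. This bundle is trivial, so on each stratum the linearization is given by a character. The character is the same on all of them, because the double locus is connected. On $U$ its weight is $m\sum_jw_j(U)$. This proves the claim.

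Consider the fixed strata $U$ with some $w_j(U)\neq0$. There are such strata, for example each $V_0$ and $V_\infty$ above. Choose one with $\mu(U)$ maximal. If some $w_j(U)>0$, let $V\supset U$ be the stratum on which only $x_j$ is allowed to be nonzero. Then $U=V_0$, and $V_\infty$ contradicts maximality. Hence all $w_j(U)\le0$, and $w<0$. Choosing $\mu(U)$ minimal gives $w>0$ in the same way. This is a contradiction.
\end{proof}

\begin{lem}\label{descent}
Let $Y$ be a connected reduced complex projective scheme with $H^1(\cO_Y)=0$ and $H^0(T_Y)=0$. Then $Y$ has a model $Y_k$ satisfying (Y3) over an algebraically closed field $k\subset\C$ of finite transcendence degree. If $Y$ is defined over $\Qb$, one can take $k=\Qb$.
\end{lem}

\begin{proof}
The last assertion is clear. In general, embed $Y$ by a complete linear system, and let $y$ be its point in the Hilbert scheme over $\Qb$. Let $V$ be the smallest closed $\mathrm{PGL}$-stable $\Qb$-subvariety containing $y$. By Rosenlicht's theorem, a dense stable open subset $V'\subset V$ has a geometric quotient $q$ over $\Qb$. By minimality $y\in V'(\C)$. Let $k$ be the algebraic closure of the field generated by the coordinates of $q(y)$. The orbit of $y$ has a $k$-point, which gives $Y_k$.

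A derivation $\partial$ of $\cO_{Y_k}$ restricts to a derivation $\delta$ of $k$. Over $k[\epsilon]/(\epsilon^2)$, the map $1+\epsilon\partial$ identifies the trivial deformation of $Y_k$ with its base change by $1+\epsilon\delta$. The hyperplane bundles correspond, since $H^1(\cO_Y)=0$. So these two deformations differ by a projective transformation and have the same image under $q$. Hence $\delta$ kills the coordinates of $q(y)$, and $\delta=0$. Then $\partial\in H^0(T_{Y_k})=0$.
\end{proof}

The field $k$ just constructed is the algebraic closure of the field of moduli of $Y$. Combining the two lemmas with Theorem \ref{K0} and Corollary \ref{motivic}, we obtain our answer to Question \ref{question}.

\begin{thm}[Invariant cycles]\label{invariant}
Let $\cY\to S$ be a minimal model of a family of CY threefolds, whose special fibre $Y$ is reducible with connected double locus. Let $Y_k$ be as in Lemma \ref{descent}. Then every class in $K_0(Y_k)$, and every class in $\HM^4(Y_k,\Q(2))$, extends to $\cY$ after an \'etale base change. If $\cY\to S$ is defined over $\Qb$, this holds with $k=\Qb$, and the extensions are defined over $\Qb$.
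\end{thm}

\begin{thm}[Limits of chain integrals]\label{main}
Let $0$ be a large complex structure limit of a family of CY threefolds, and let $c\in\cB$. After a finite base change, there are a cycle $Z\in\CH^2(X)_\Q$ and chains $\Gamma_t$ with $\partial\Gamma_t=Z_t$ such that
\[
(2\pi i)^2\int_{\Gamma_t}\Omega_t\Big/\int_{\gamma_t}\Omega_t
\]
is holomorphic at $t=0$ and has the value $c$ there. In particular, the volume of any complete hyperbolic $3$-manifold of finite volume is the imaginary part of such a limit.
\end{thm}

\begin{proof}
Take a minimal model. Since $Y$ is Du Bois, specialization is an isomorphism $W_0H^3(Y)\simeq W_0H^3_{\lim}$, and this group is $H^3$ of the dual complex of $Y$ \cite[\S\S2, 6]{KLSV}. As $N^3\ne0$, it is the line spanned by the Poincar\'e dual of $\gamma_t$. Let $\alpha\in W_0H^3(Y,\Q)$ be the corresponding generator.

The dual complex has dimension three, so some stratum is a point. All minimal strata have the same dimension \cite[Thm.~4.40]{Ko}, so every $Y_i$ contains such a point. The pair formed by $Y_i$ and its boundary $\bigcup_{j\neq i}Y_i\cap Y_j$ is therefore not plt. A dlt pair with trivial log canonical class and disconnected reduced boundary is plt \cite[Prop.~4.37]{Ko}. So the boundary of each $Y_i$ is connected, and hence so is the double locus.

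Choose $\xi\in K_3(\Qb)_\Q$ such that $c$ represents $\reg(\xi)$. The class $\alpha\cup\xi$ is defined on $Y_k$, so it extends by Theorem \ref{invariant}. Now apply Proposition \ref{limit}.
\end{proof}

For the mirror quintic the converse also holds. Let $P$ be a smooth projective crepant toric resolution of $\PP^4/\mu_5^3$. The mirror quintic is the pencil
\[
x_0x_1x_2x_3x_4+t(x_0^5+\dots+x_4^5)=0
\]
on $P$. It has $b_3(X_t)=4$ and a large complex structure limit at $t=0$. Let $F$ be the algebraic closure of $\Qb(t)$ in the field of Puiseux series. Recall that $\Griff^2$ is the group of homologically trivial cycles of codimension two modulo algebraic equivalence.

\begin{cor}\label{quintic}
For the mirror quintic there is a surjective homomorphism
\[
\xi:\Griff^2(X_F)_\Q\longrightarrow K_3(\Qb)_\Q
\]
with the following property. For every homologically trivial cycle $Z$ on $X_F$, the chains $\Gamma_t$ can be chosen so that $w(t)$ has a finite limit, and every such limit represents $\reg(\xi(Z))$. Thus the set of all these limits is exactly $\cB$.
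\end{cor}

\begin{proof}
The Fermat member of the pencil is transversal to the toric strata of $P$, and meets the two dimensional ones in rational curves. Blow up successively the strict transforms of its intersections with the toric divisors. This gives a semistable model over $\Qb$ whose strata are blowups of toric varieties along rational curves and points. So the strata have Tate motives. After any base change, toroidal semistable reduction \cite{KKMS} gives strata that are unions of torus bundles over the old open strata, so these are again mixed Tate.

Given $Z$, take such a model $\cX$ over which it is defined, and let $z$ be its closure. The class of $z$ in $H^4(X_0)$ dies in $H^4_{\lim}$. By the Clemens-Schmid sequence and weights, it comes from $H_4$ of the components of $X_0$, which is spanned by divisors. After subtracting a vertical cycle from $z$, we may assume that this class is zero.

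The same sequence shows that $H^3(X_0)$ surjects onto $\ker N=\Q(0)$, with kernel pure of weight three. That kernel is zero, since $X_0$ is mixed Tate. So $H^3(X_0)=\Q(0)$ is spanned by $\alpha$. Mixed Tate motives over $\Qb$ form the heart of a $t$-structure \cite{Le}, and therefore
\[
\ker\big(\HM^4(X_0,\Q(2))\to H^4(X_0,\Q)\big)=\operatorname{Ext}^1(\Q(0),\Q(2))=\alpha\cup K_3(\Qb)_\Q .
\]
Hence $z|_{X_0}=\alpha\cup\xi(Z)$ for some $\xi(Z)$, and Proposition \ref{limit} applies. Another choice of chains adds to $w(t)$ a period over a rational cycle. Since $N$ has a single Jordan block, the limit stays finite only if that cycle is a multiple of $\gamma_t$. So the limit is well defined modulo $(2\pi i)^2\Q$.

This argument applies to every embedding $\Qb\to\C$. By Borel's theorem \cite{Bo}, an element of $K_3(\Qb)_\Q$ is determined by its regulators at all embeddings. So $\xi(Z)$ depends only on $Z$, and is additive. If $Z$ is algebraically equivalent to zero, it bounds chains supported on surfaces. Then $w=0$ at every embedding, and $\xi(Z)=0$. Finally, $\xi$ is surjective by the proof of Theorem \ref{main}, which here takes place over $\Qb$.
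\end{proof}

\section{Concluding remarks}\label{concluding}

Theorem \ref{invariant} also applies away from large complex structure limits. Consider a Tyurin degeneration over $\Qb$, in which $\cY$ is smooth and $Y$ consists of two components meeting along a K3 surface $D$. The Mayer-Vietoris sequence gives a map
\[
\CH^2(D,1)_\Q=\HM^3(D,\Q(2))\longrightarrow\HM^4(Y,\Q(2)).
\]
By the theorem, the image of every higher Chow cycle on $D$ defined over $\Qb$ is the specialization of an ordinary cycle on the CY threefolds. This reverses, for such degenerations, the passage from $K_0$ to $K_1$ studied in \cite{dA}.

The CY condition enters through the duality \eqref{serre} and the residue argument of Lemma \ref{glue}, and it cannot be dropped. Degenerate a very general sextic in $\PP^4$ to six general hyperplanes. A semistable model has $W_0H^3(X_0)\ne0$, so it carries classes $\alpha\cup\xi$ with nonzero Abel-Jacobi invariant. But the Abel-Jacobi image of a very general sextic threefold is torsion, by the theorem of Green and Voisin \cite{Gr}. By the limit theorem these classes do not extend.

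We close with what has not been proved. Lemma \ref{fields} does not cover special fibres that are chains of three or more components, where $\G_m$ can act on a middle component. For an arbitrary large complex structure limit we have shown that all of $\cB$ occurs, but we have determined the full set of limits only for the mirror quintic. Finally, the construction gives no useful bound on the degree or genus of the curves, and it prescribes only the constant term of $w(t)$. It would be interesting to compute the higher coefficients for the cycle attached to a hyperbolic $3$-manifold, and to compare them with open Gromov-Witten invariants of the mirror.

\end{document}
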